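\documentclass[11pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\DBM}{\mathrm{DBM}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\NN}{\mathcal N}
\newcommand{\ii}{\mathrm i}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\dd}{\mathbf d}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The tacnode process for every $\beta$\\ and its universality for deformed Wigner matrices}
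\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two groups of non-intersecting Brownian bridges whose limit shapes touch in one point are described near that point by the tacnode process. This process belongs to the symmetry class $\beta=2$, and its known constructions use determinantal formulas. We construct a tacnode point process for every $\beta>0$, including the real symmetric case, as the critical limit of Dyson bridges with two starting points and two ending points. The limit is built from the Airy$_\beta$ point process pressed against a wall. For $\beta=2$ this gives a probabilistic reason for the appearance of the Hastings-McLeod function. We also prove universality for real and complex Wigner matrices with a diagonal deformation, at a point where the density vanishes like a square root on both sides. The local statistics there depend only on the symmetry class and on the microscopic limit of the deformation, and the tacnode process arises for arbitrary entry distributions with bounded moments. The proofs rest on a new positive product formula for multivariate Bessel functions and on a replacement argument that needs no local law.
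\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

Non-intersecting Brownian motions have been a rich source of universal point processes. When one group of paths runs between two upper points and a second group runs between two lower points, there are three regimes. The groups fill two disjoint ellipses, or they merge for a while, or they fill two ellipses that touch. The point of contact in the last case is called a tacnode.

Delvaux, Kuijlaars and Zhang \cite{DKZ} found the limiting correlation kernel at the tacnode. They expressed it through a $4\times4$ Riemann-Hilbert (RH) problem and discovered that it involves the Hastings-McLeod solution of Painlev\'e~II. Formulas with Airy resolvents were obtained in \cite{AFV,Joh,FV}, and the two descriptions were identified in \cite{Del,Kui}. Later work includes the $k$-tacnode processes \cite{BL} and large gap asymptotics \cite{YZ,Xu}.

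All these results concern determinantal processes. They leave two basic questions about the tacnode as a universality class.

The first is whether it exists in the other symmetry classes. The sine and Airy processes have analogues for every Dyson index $\beta>0$, see \cite{VV,RRV,GXZ,HZ}. To our knowledge no tacnode limit has been established for any $\beta\ne2$. Even for real symmetric matrices the density of the bridge is a product of two spherical integrals, with no known Pfaffian form.

The second was raised in \cite{DKZ}: what happens in other models whose density vanishes like a square root on both sides of a point? Duits and Geudens \cite{DG} found a different kernel with this vanishing in a two-matrix model. Claeys, Kuijlaars, Liechty and Wang \cite{CKLW} showed that the vanishing occurs whenever a GUE matrix of critical variance is added to a matrix whose density has a quadratic zero. Their microscopic results concern subcritical variance. The edge and cusp universality theorems for deformed Wigner matrices \cite{LS,EKS,CEKS} do not cover such a point, because the solution of the Dyson equation is unbounded there.

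In this paper we answer the first question, and we answer the second for additive matrix models. Our main result, Theorem~\ref{thm:main}, says that the model of \cite{DKZ} has a tacnode limit for every $\beta>0$. The two groups may have different sizes, the time may be anywhere in the critical window, and a fixed number of paths may cross from one group to the other. For $\beta=1,2$ the limit survives when the Gaussian noise is replaced by a Wigner matrix.

The mechanism is an exact identity. At a fixed time the bridge has the law of a Dyson Brownian motion without any conditioning, started from an explicit random configuration. That configuration is a function of a Laguerre $\beta$-ensemble confined by a wall. The tacnode forms precisely when the soft edge of this ensemble reaches the wall.

For $\beta=2$, Liechty and Wang \cite{LW} obtained the $4\times4$ RH problem as an integral transform of the $2\times2$ problem for Painlev\'e~II. Our description may be seen as a probabilistic counterpart of their result. The meeting of a soft and a hard edge was analyzed for $\beta=2$ in \cite{CK}. Writing a matrix bridge as the sum of its two endpoints and independent noise is familiar from the work of Guionnet \cite{Gui}.

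Our results concern one time. We do not construct a multi-time process, and we do not treat bridges with more than two starting or ending points.

\section{Statement of results}\label{sec:results}

Throughout the paper $\beta>0$ is fixed and $\theta=\beta/2$. We write $\Delta(x)=\prod_{i<j}|x_i-x_j|$, and $\HH$ is the open upper half-plane. Convergence of point processes refers to the vague topology.

\subsection{Dyson bridges}

Dyson Brownian motion is the solution of
\begin{equation}\label{eq:DBM}
dx_i=\theta^{-1/2}\,dB_i+\sum_{j\ne i}\frac{dt}{x_i-x_j},\qquad i=1,\dots,n.
\end{equation}
It is well defined for all $\beta>0$ and all initial points $c\in\R^n$, see \cite{CL}. We write $\DBM_t(c)$ for its position at time $t$. This has density $p_t(c,x)\Delta(x)^\beta$, where
\begin{equation}\label{eq:heat}
p_t(c,x)=C_t\,e^{-\theta(|c|^2+|x|^2)/2t}\,J(\theta x/t,c)
\end{equation}
and $J$ is the multivariate Bessel function of type $A$ with multiplicity $\theta$, see \cite{Ros,Dem}. For $\beta=1,2,4$ the function $J$ is the spherical integral over the orthogonal, unitary or symplectic group.

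Let $a\in\R^n$ have $k$ entries $a_1$ and $n-k$ entries $a_2<a_1$. Let $b\in\R^n$ have $l$ entries $b_1$ and $n-l$ entries $b_2<b_1$. Here $1\le k,l\le n-1$. At time $t\in(0,1)$, the Dyson bridge from $a$ to $b$ has density
\begin{equation}\label{eq:bridge}
\frac{p_{t/n}(a,x)\,p_{(1-t)/n}(x,b)}{p_{1/n}(a,b)}\,\Delta(x)^\beta .
\end{equation}
For $\beta=2$ and $k=l$ this is the model of \cite{DKZ}. For $\beta=1$ it describes the eigenvalues of a real symmetric Brownian matrix with prescribed initial and final spectrum. We put
\[
n_1=\min(k,l),\quad n_2=n-\max(k,l),\quad m=\min(n_1,n_2),\quad \kappa=k-l,\quad \kappa'=n_1-n_2 .
\]
Thus $n_j$ paths go from $a_j$ to $b_j$, and $|\kappa|$ paths change group. We also put
\begin{equation}\label{eq:vtau}
v=\frac{t(1-t)}n,\qquad \tau=n(a_1-a_2)(b_1-b_2),\qquad \bar c=(1-t)\frac{a_1+a_2}2+t\,\frac{b_1+b_2}2 .
\end{equation}

\subsection{Double scaling limit}\label{sec:scaling}

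We keep $\kappa$ fixed and let the other parameters depend on $n$, with $n_j/n\to p_j>0$. Define
\[
\mu=(\sqrt{n_1}+\sqrt{n_2})^2,\qquad \varsigma=\frac{(n_1n_2)^{1/6}}{(\sqrt{n_1}+\sqrt{n_2})^{4/3}} .
\]
We assume critical separation and a time in the critical window, that is,
\begin{equation}\label{eq:scaling}
\sigma_n:=\varsigma(\tau-\mu)\to\sigma\in\R,\qquad
h_n:=n^{1/3}\,\frac{(1-t)(a_1-a_2)-t(b_1-b_2)}{2\sqrt{t(1-t)}}\to h\in\R .
\end{equation}
Positions are measured from the midpoint between the two ellipses:
\begin{equation}\label{eq:X}
X_i=\frac{n^{2/3}(x_i-x_{\crit})}{\sqrt{t(1-t)}},\qquad x_{\crit}=\bar c-\sqrt v\,(\sqrt{n_1}-\sqrt{n_2}).
\end{equation}

\subsection{A product formula}

Let $\epsilon^k\in\R^n$ have $k$ entries $1$ followed by $n-k$ entries $-1$. Given $r,s\in\R$ and $\nu\in[0,1]^m$, let $c(\nu)\in\R^n$ consist of the $2m$ numbers
\[
\pm\sqrt{(r-s)^2+4rs\,\nu_j},\qquad j=1,\dots,m,
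\]
together with $|\kappa|$ copies of $(r-s)\sgn\kappa$ and $|\kappa'|$ copies of $(r+s)\sgn\kappa'$. Consider the Jacobi weight
\begin{equation}\label{eq:Jacobi}
\Delta(\nu)^\beta\prod_{j=1}^m\nu_j^{\alpha}(1-\nu_j)^{\alpha'},\qquad
\alpha=\theta(|\kappa|+1)-1,\quad \alpha'=\theta(|\kappa'|+1)-1 .
\end{equation}

\begin{theorem}\label{thm:product} (Product formula:)
If $\nu$ has density proportional to \eqref{eq:Jacobi}, then for all $\beta>0$, $r,s\in\R$ and $x\in\mathbb C^n$,
\[
J(x,r\epsilon^k)\,J(x,s\epsilon^l)=\E\,J(x,c(\nu)).
\]
\end{theorem}

For $\beta=1,2,4$ this expresses the classical fact that the angles between two random subspaces form a Jacobi ensemble, see e.g.\ \cite{Col}. For other $\beta$ there are no matrices, and the theorem proves a case of the positivity conjecture for $\beta$-addition, see \cite{GM,BCG}.

\begin{corollary}\label{cor:mixture}
Take $r=(1-t)(a_1-a_2)/2$ and $s=t(b_1-b_2)/2$. Let $\nu$ have density proportional to \eqref{eq:Jacobi} times $\exp(\theta\tau\sum_j\nu_j)$. Then $\bar c+\DBM_v(c(\nu))$ has the density \eqref{eq:bridge}.
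\end{corollary}

\subsection{The Airy$_\beta$ process against a wall}

Put $\bar\eta_j=(3\pi j/2)^{2/3}$. For a non-decreasing sequence $\eta$ with $\eta_j-\bar\eta_j$ bounded, define
\begin{equation}\label{eq:Gamma}
\Gamma^K_\eta(q)=\lim_{N\to\infty}\Big(\sum_{K<j\le N}\frac1{q+\eta_j}-\frac2\pi\sqrt{\bar\eta_N}\Big),\qquad \Gamma_\eta=\Gamma_\eta^0 .
\end{equation}
The counting function of $\eta$ is $\frac2{3\pi}x^{3/2}+O(1+\sqrt x)$. Comparison with the density $\sqrt x/\pi$ shows that the limit exists, and that for every $\delta>0$
\begin{equation}\label{eq:Gammaasy}
\Gamma_\eta(q)=-\sqrt q+O(|q|^{-1/2}),\qquad q\to\infty,\quad|\arg q|\le\pi-\delta .
\end{equation}

\begin{definition}
Let $\alpha>-1$ and $\sigma\in\R$. A random sequence $0<\eta_1<\eta_2<\cdots$ is an \emph{$(\alpha,\sigma)$-wall process} if $\eta_j-\bar\eta_j\to\sigma$ almost surely, and if for every $K$ the conditional density of $\eta_1,\dots,\eta_K$ given the other points is proportional to
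\begin{equation}\label{eq:Gibbs}
\Delta(\eta_1,\dots,\eta_K)^\beta\prod_{i=1}^K\eta_i^\alpha\exp\Big(-\beta\int_0^{\eta_i}\Gamma^K_\eta(-x)\,dx\Big),\qquad 0<\eta_1<\dots<\eta_K<\eta_{K+1}.
\end{equation}
\end{definition}

Let $\nu$ be as in Corollary~\ref{cor:mixture}, arranged in increasing order, and put
\begin{equation}\label{eq:etan}
\eta_j^{(n)}=\varsigma\tau\nu_j,\qquad \Gamma_n(q)=\sum_j\frac1{q+\eta^{(n)}_j}-\ell_n,\qquad \ell_n=\frac1{2\varsigma}\Big(1-\frac{|\kappa'|}\mu\Big).
\end{equation}
Let $\mathfrak a_1<\mathfrak a_2<\cdots$ be the eigenvalues of the stochastic Airy operator of \cite{RRV}.

\begin{theorem}\label{thm:wall} (Wall process:)
For every $\alpha>-1$ and $\sigma\in\R$ an $(\alpha,\sigma)$-wall process $\eta$ exists and is unique in law. For $\alpha=0$ it is $(\sigma+\mathfrak a_j)_j$ conditioned on $\sigma+\mathfrak a_1>0$. In the double scaling limit, with $\alpha$ as in \eqref{eq:Jacobi}, the pair $(\eta^{(n)},\Gamma_n)$ converges in law to $(\eta,\Gamma_\eta)$, coordinatewise and locally uniformly on $\HH$.
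\end{theorem}

\subsection{Universality at two touching square roots}

A \emph{source} is a triple $\dd=(x_0,T,y)$ with $x_0\in\R$, $T>0$ and $y$ a real vector of any length. Its \emph{points} are $x_0+\DBM_T(Ty)$. Its \emph{symbol} and its \emph{measure} are
\[
Z_{\dd}(w)=x_0+Tw+\sum_j\frac1{w-y_j},\qquad \rho_{\dd}=\sum_j\delta_{y_j}.
\]

\begin{definition}\label{def:conv}
Sources $\dd_n$ \emph{converge to $Z$} if $Z_{\dd_n}\to Z$ locally uniformly on $\HH$ and the measures $(1+y^4)^{-1}\rho_{\dd_n}(dy)$ converge weakly to a finite measure $(1+y^4)^{-1}\rho(dy)$. The limit is \emph{of tacnode type} if $\rho([-R,R])=O(R^3)$ as $R\to\infty$ and
\begin{equation}\label{eq:type}
\lim_{L\to\infty}L^{-2}Z(Lw)=\gamma w^2,\qquad \gamma=(r_2+\ii r_1)^{-2},
\end{equation}
locally uniformly on $\HH$, for some $r_1,r_2>0$.
\end{definition}

A \emph{Wigner matrix} is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $H$ with independent centered entries on and above the diagonal. We require $\E|H_{ij}|^2=1$ for $i\ne j$, and in the complex case also $\E H_{ij}^2=0$ for $i\ne j$. Each moment of the entries is bounded uniformly in the indices and the size.

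\begin{theorem}\label{thm:univ} (Universality:)
Suppose that the sources $\dd_n$ converge to a function $Z$ of tacnode type.
\begin{enumerate}
\item[\rm (a)] For every $\beta>0$ the points of $\dd_n$ converge in law to a point process $\mathcal P_\beta(Z)$, whose law depends only on $\beta$ and $Z$. Its numbers of points in $[0,x]$ and in $[-x,0]$, divided by $\frac2{3\pi}x^{3/2}$, tend in probability to $r_1$ and $r_2$ as $x\to\infty$.
\item[\rm (b)] For $\beta=1,2$ and any Wigner matrices $H$, the eigenvalues of $x_0+T\diag(y)+\sqrt T\,H$ converge in law to $\mathcal P_\beta(Z)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The simplest example has entries $\pm j^{1/3}$ for $1\le j\le n/2$, with $x_0=0$ and $T=\sum_j y_j^{-2}$. After division by $T^2$, the matrix in (b) is a diagonal matrix whose density has a quadratic zero, plus noise of critical variance. This is the critical situation of \cite{CKLW}.
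\end{remark}

\subsection{Critical limit of the bridges}

Put $r_j=p_j^{1/4}$, $\gamma=(r_2+\ii r_1)^{-2}$ and $\Omega=(r_1^2+r_2^2)^{4/3}(r_1r_2)^{-2/3}$.

\begin{definition}
Let $\eta$ be the $(\alpha,\sigma)$-wall process with $\alpha=\theta(|\kappa|+1)-1$, and let
\begin{equation}\label{eq:Ztac}
Z_\eta(w)=\Big(w^2-\frac{h^2+\Omega\sigma}2\Big)\Re\gamma+\frac{|\kappa|}{w-h\sgn\kappa}-\frac{2w}\Omega\,\Gamma_\eta\Big(\frac{h^2-w^2}\Omega\Big).
\end{equation}
The \emph{tacnode$_\beta$ process} with parameters $p_1,\sigma,h,\kappa$ is the point process which, given $\eta$, has the law of $\mathcal P_\beta(Z_\eta)$.
\end{definition}

We can now state our main result.

\begin{theorem}\label{thm:main} (Tacnode limit for every $\beta$:)
Let $\beta>0$. Almost surely $Z_\eta$ is a limit of sources and is of tacnode type, so the tacnode$_\beta$ process is well defined. In the double scaling limit of Section~{\rm\ref{sec:scaling}}, the rescaled positions \eqref{eq:X} of the Dyson bridge converge in law to the tacnode$_\beta$ process.

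For $\beta=1,2$ the same limit holds if the $x_i$ are the eigenvalues of $\bar c+\diag c(\nu)+\sqrt v\,H$, where $c(\nu)$ is as in Corollary~{\rm\ref{cor:mixture}} and $H$ is any Wigner matrix independent of $\nu$.
\end{theorem}

\begin{remark}
Take $\beta=2$ and $\kappa=h=0$. By \cite{DKZ} the limit is then determinantal, up to a translation with the kernel $K^{tacnode}$ of that paper. So this kernel also governs non-Gaussian matrices. In the notation of \cite{DKZ}, formula \eqref{eq:scaling} gives
\[
\sigma=(p_1p_2)^{1/6}(\sqrt{p_1}+\sqrt{p_2})^{-4/3}(L_5-L_6),
\]
which is exactly the argument of their Painlev\'e function. Here $\alpha=0$, so $\eta$ is an Airy point process conditioned on an event of probability $F_2(\sigma)$, the Tracy-Widom distribution function. This accounts for the Hastings-McLeod solution, whose square is $-(\log F_2)''$.
\end{remark}

\subsection{About the proofs}

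Part~I finds the random source of the bridge and its limit. Theorem~\ref{thm:product} is proved in Section~\ref{sec:product} by a computation with Dunkl operators. Theorem~\ref{thm:wall} is proved in Section~\ref{sec:wall} by monotonicity, starting from the soft edge theorem of \cite{RRV}.

Part~II passes from the source to its points. Theorem~\ref{thm:univ} is proved in Sections~\ref{sec:a} and~\ref{sec:b}, independently of Part~I, and Theorem~\ref{thm:main} in Section~\ref{sec:main}. We add the entries of a source one at a time, by an interlacing step of the kind used in \cite{For,NV}, and compare sources in the manner of Lindeberg, cf.\ \cite{Cha}. A step changes the Stieltjes transform by a bounded amount. For compactly supported test functions the comparison therefore needs no a priori estimate. Tightness is proved afterwards, by using the same comparison on a large scale.

\part{The source of the bridge}

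\section{Proof of Theorem~\ref{thm:product}}\label{sec:product}

We use standard facts about the Dunkl operators
\[
D_i=\partial_i+\theta\sum_{j\ne i}\frac{1-s_{ij}}{x_i-x_j},
\]
where $s_{ij}$ exchanges $x_i$ and $x_j$, see \cite{Ros}. They commute, and they obey the Leibniz rule when one factor is symmetric. The pairing $[p,q]=(p(D)q)(0)$ on real polynomials is symmetric, permutation invariant and positive definite. The Dunkl kernel $E_c(x)$ is entire, with $D_iE_c=c_iE_c$, $E_c(0)=1$ and $s_{ij}E_c=E_{s_{ij}c}$. The function $J(\cdot,c)$ is the average of $E_{c'}$ over the permutations $c'$ of $c$. It satisfies $J(x,c+\lambda)=e^{\lambda\sum x_i}J(x,c)$ for scalar $\lambda$. It also has the expansion in Jack polynomials \cite{BF}
\begin{equation}\label{eq:Jack}
J(x,c)=\sum_\lambda\frac{C_\lambda(x)\,C_\lambda(c)}{|\lambda|!\,C_\lambda(1^n)} .
\end{equation}

The theorem is unchanged if we exchange $(r,k)$ and $(s,l)$. It is also unchanged if we replace $(r,k,\nu)$ by $(-r,n-k,1-\nu)$. So we may assume that $k\le l\le n-k$. Then $m=k$ and $\kappa,\kappa'\le0$.

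Let $f=J(\cdot,r\epsilon^k)$ and $g=J(\cdot,s\epsilon^l)$. Let $\mathcal S$ be the ring of polynomials in $c_1,\dots,c_n,r,s$ that are symmetric in $c$. For $p\in\mathcal S$ put
\[
\mathcal E(p)=\big(p(D)(fg)\big)(0).
\]
This is a polynomial in $r,s$, and $\mathcal E$ preserves the degree of homogeneity. Since $p(D)J(\cdot,c)(0)=p(c)$ and the pairing is non-degenerate, it suffices to prove that
\begin{equation}\label{eq:goal}
\mathcal E(p)=\E\,p(c(\nu)),\qquad p\in\mathcal S .
\end{equation}
We write $K_i$ for the polynomial $c_i^2-r^2-s^2$ and also for the operator $D_i^2-r^2-s^2$.

\subsubsection*{Step 1: odd power sums}

Put $f_i=\partial_if$ and $g_i=\partial_ig$. Since $D_i^2f=r^2f$ and $D_i^2g=s^2g$, we have $K_i(fg)=2f_ig_i$. From $s_{ij}f_i=f_j$ and $s_{ij}g_i=g_j$ we get
\[
D_i(f_ig_i)=r^2fg_i+s^2f_ig-\theta\sum_{j\ne i}\frac{(f_i-f_j)(g_i-g_j)}{x_i-x_j}.
\]
Multiply by $2x_i$ and sum over $i$. We have $\sum x_if_i=r\partial_rf$ and $\sum f_i=(2k-n)rf$, and similarly for $g$. Also
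\[
\sum_{i<j}(f_i-f_j)(g_i-g_j)=n\sum_if_ig_i-\sum_if_i\sum_jg_j .
\]
The result is
\begin{equation}\label{eq:key}
\sum_ix_iD_iK_i(fg)=\mathcal Y(fg)+p_*(D)(fg),
\end{equation}
where $\mathcal Y=2rs(r\partial_s+s\partial_r)$ and $p_*=2\theta(2k-n)(2l-n)rs-\theta n\sum_iK_i\in\mathcal S$.

Apply $p(D)$ to \eqref{eq:key} and set $x=0$. For symmetric $p$ we have $[p,x_i\phi]=[\partial_ip,\phi]$. Hence
\begin{equation}\label{eq:deriv}
\mathcal E(\mathcal Xp)=\mathcal Y\mathcal E(p)+\mathcal E(p_*p),\qquad \mathcal X:=\sum_ic_iK_i\,\partial_{c_i}+\mathcal Y .
\end{equation}
Let $\mathcal I$ be the ideal of those $q\in\mathcal S$ for which $\mathcal E(pq)=0$ for all $p\in\mathcal S$. Since $\mathcal X$ is a derivation, \eqref{eq:deriv} shows that $\mathcal X\mathcal I\subset\mathcal I$. Consider
\[
q_j=\sum_ic_i^{2j+1}-\kappa'(r+s)^{2j+1}-\kappa(r-s)^{2j+1},\qquad j\ge0 .
\]
We have $q_0(D)(fg)=0$, so $q_0\in\mathcal I$. Each of $u=c_i$, $u=r+s$ and $u=r-s$ satisfies $\mathcal Xu=u(u^2-r^2-s^2)$. Therefore
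\[
\mathcal Xq_j=(2j+1)\big(q_{j+1}-(r^2+s^2)q_j\big),
\]
and by induction every $q_j$ lies in $\mathcal I$. Every $q_j$ also vanishes at $c=c(\nu)$. Power sums generate the symmetric polynomials, so it remains to prove \eqref{eq:goal} for
\begin{equation}\label{eq:even}
p=\prod_e\Big(\sum_iK_i^{j_e}\Big),\qquad d:=\sum_ej_e .
\end{equation}

\subsubsection*{Step 2: leading order as $s\to0$}

Put $\hat g=J(\cdot,\epsilon^l)$, so that $g(x)=\hat g(sx)$. Let $\hat D_i$ be the Dunkl operators of the group $S_k\times S_{n-k}$. Let $P(c,K)$ be a polynomial that is homogeneous of degree $d$ in $K$ and invariant under simultaneous permutations of $c$ and $K$. We claim that for fixed $r\ne0$,
\begin{equation}\label{eq:leading}
\mathcal E(P)=s^d\,\Big(P\big(r\epsilon^k,(2r\epsilon^k_i\hat D_i)_i\big)\hat g\Big)(0)+O(s^{d+1}).
\end{equation}
Indeed, if $\phi$ is a polynomial and $c'$ is a permutation of $r\epsilon^k$, then
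\[
D_i(\phi E_{c'})=c_i'\phi E_{c'}+(\partial_i\phi)E_{c'}+\theta\sum_{j\ne i}\frac{\phi-s_{ij}\phi}{x_i-x_j}\,E_{s_{ij}c'} .
\]
On formal sums of such terms write $D_i=A_i+N_i+N_i'$. Here $A_i$ multiplies by $c_i'$, the operator $N_i'$ collects the terms with $c_j'=-c_i'$, and $N_i$ is the rest. Thus $N_i$ keeps $c'$ and acts on $\phi$ as the Dunkl operator of the stabilizer of $c'$. Since $N_i'$ reverses the sign of $c_i'$, it anticommutes with $A_i$. It follows that
\[
K_i=2A_iN_i+(N_i+N_i')^2-s^2 .
\]
The operators $N_i$ and $N_i'$ lower the degree of $\phi$ by one. Apply a word with $e$ such letters to $fg$ and evaluate at $0$. Only the degree $e$ part of $g$ contributes, and it carries the factor $s^e$. So the lowest order in $s$ is obtained by replacing $D_i$ with $A_i$ and $K_i$ with $2A_iN_i$. All $c'$ contribute equally by symmetry, and \eqref{eq:leading} follows.

For $p$ as in \eqref{eq:even}, the polynomial $\mathcal E(p)$ is thus divisible by $s^d$. The same argument with $f$ and $g$ exchanged shows that it is divisible by $r^d$. It is homogeneous of degree $2d$, so it is a constant multiple of $(rs)^d$.

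\subsubsection*{Step 3: the constant}

The polynomial $\sum_ic_iK_i^j-\kappa'(r+s)(2rs)^j-\kappa(r-s)(-2rs)^j$ is a combination of $q_0,\dots,q_j$. Inside $\mathcal E$ we may therefore replace $\sum_iK_i^j$ by
\[
\sum_i\Big(1+\frac{c_i}r\Big)K_i^j+(2rs)^j\Big(|\kappa'|\Big(1+\frac sr\Big)+(-1)^j|\kappa|\Big(1-\frac sr\Big)\Big).
\]
Now \eqref{eq:leading} and the conclusion of Step 2 give
\begin{equation}\label{eq:const}
\mathcal E(p)=(2rs)^d\Big(\prod_e\Big(2\sum_{i\le k}\hat D_i^{j_e}+|\kappa'|+(-1)^{j_e}|\kappa|\Big)\hat g\Big)(0).
\end{equation}
Only the variables $x'=(x_1,\dots,x_k)$ are differentiated, so the others may be set to zero first. Let $[u]_\lambda=\prod_i(u-(i-1)\theta)_{\lambda_i}$. Kadell's integral \cite{Kad} states that, for $\lambda$ with at most $k$ parts,
\[
\frac{\E\,C_\lambda(\nu)}{C_\lambda(1^k)}=\frac{[\alpha+1+(k-1)\theta]_\lambda}{[\alpha+\alpha'+2+2(k-1)\theta]_\lambda}.
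\]
The right-hand side equals $[\theta l]_\lambda/[\theta n]_\lambda=C_\lambda(1^l)/C_\lambda(1^n)$. By \eqref{eq:Jack} and the shift rule for $J$, we get $\hat g(x',0)=\E\,J(x',2\nu-1)$, with the Bessel function in $k$ variables on the right. So in \eqref{eq:const} we may replace $\hat D_i$ by $2\nu_i-1$ and take the expectation.

At $c=c(\nu)$ the numbers $K_i/(2rs)$ are $2\nu_j-1$, each twice, together with $|\kappa'|$ copies of $1$ and $|\kappa|$ copies of $-1$. Hence \eqref{eq:const} equals $\E\,p(c(\nu))$, which proves \eqref{eq:goal}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:mixture}]
By \eqref{eq:heat}, the density \eqref{eq:bridge} is proportional to
\[
\Delta(x)^\beta e^{-\theta|x|^2/2v}\,J(\theta x/v,(1-t)a)\,J(\theta x/v,tb).
\]
By Theorem~\ref{thm:product} and the shift rule, this is proportional to the average of $e^{\theta|c|^2/2v}p_v(c,x)\Delta(x)^\beta$ over $c=\bar c+c(\nu)$, with $\nu$ distributed according to \eqref{eq:Jacobi}. Finally $|c|^2=8rs\sum_j\nu_j+\text{const}$, and $4rs/v=\tau$.
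\end{proof}

\section{Proof of Theorem~\ref{thm:wall}}\label{sec:wall}

Let $\PP[N,w]$ be the law of $N$ increasing points with density proportional to $\Delta(\eta)^\beta\prod_jw(\eta_j)$. Let $w_0(x)=\Lambda^{\alpha'}e^{-\theta\Lambda}\mathbf 1_{\Lambda>0}$ with $\Lambda=\tau-x/\varsigma$. Then $\PP[m,w_0]$ is a Laguerre ensemble in soft edge coordinates, and $\eta^{(n)}$ has the law $\PP[m,w_0\,x^\alpha\mathbf 1_{x>0}]$. In this section $\alpha>-1$ is arbitrary. For each ensemble below we define $\Gamma_n$ by \eqref{eq:etan}.

Put $\hat\eta_j=\max(\eta_j,1)$. We say that a sequence of ensembles has \emph{regular tails} if
\begin{equation}\label{eq:tails}
\sum_{j>K}\hat\eta_j^{-1}-\ell_n+\frac2\pi\sqrt{\bar\eta_K}\to0\qquad\text{and}\qquad\sum_{j>K}\hat\eta_j^{-2}\to0
\end{equation}
in probability, as first $n\to\infty$ and then $K\to\infty$. Suppose that the points converge in law to a sequence $\eta$ with $\eta_j-\bar\eta_j$ almost surely bounded. Then \eqref{eq:tails} is equivalent to the joint convergence of $\Gamma_n$ to $\Gamma_\eta$. This follows from the identity $-\Im\Gamma_n(\ii)=\sum_j(1+\eta_j^2)^{-1}$ and the bound $|(q+x)^{-1}-x^{-1}|\le2|q|x^{-2}$ for $x\ge2|q|$. The convergence then holds locally uniformly away from the poles of $\Gamma_\eta$.

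\subsection{The Laguerre ensemble}

We use two results of Ram\'\i rez, Rider and Vir\'ag. First, for $\sigma_n=0$ the points of $\PP[m,w_0]$ converge to $(\mathfrak a_j)$ in finite-dimensional distributions \cite[Theorem~1.4]{RRV}. Second, $\PP(\mathfrak a_1>x)>0$ for every $x$, by the tail asymptotics in \cite[Theorem~1.3]{RRV}. Estimates like those in the next proof are known, see \cite{BMP,HZ}. We include the argument for completeness.

\begin{lemma}\label{lem:Lag}
Almost surely $\mathfrak a_j-\bar\eta_j\to0$. For every fixed integer $d$, the ensembles $\PP[m+d,w_0]$ converge to $(\sigma+\mathfrak a_j)$ and have regular tails.
\end{lemma}

\begin{proof}
Adding $d$ to $n_1$ and $n_2$ changes $\mu$ by $O(1)$, and it changes $\varsigma$ and $\ell_n$ by factors $1+O(1/n)$. So we may take $d=0$ and, after a translation, $\sigma_n=0$.

Let $\Lambda_j=\mu-\eta_j/\varsigma$ and $G(z)=\sum_j(z-\Lambda_j)^{-1}$. Integration by parts against the vector field $\Lambda_j/(z-\Lambda_j)$ gives, for smooth $F$ that is bounded along with its gradient,
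\begin{equation}\label{eq:loop}
\E\Big[\Big(G^2-\Big(1-\frac{\alpha'}{\theta z}\Big)G+\frac mz+\Big(1-\frac1\theta\Big)G'\Big)F\Big]=-\frac1\theta\,\E\sum_j\Big(\frac1{z-\Lambda_j}-\frac1z\Big)\frac{\partial F}{\partial\Lambda_j}.
\end{equation}
Fix $q$ with $\Re q\le0$ and $\Im q\ge|q|^{-1/2}$, and take $z=\mu+q/\varsigma$. Then $G=\varsigma(\ell_n+\Gamma_n(q))$. We have $\varsigma^3=\sqrt{n_1n_2}/\mu^2$ and
\[
G^2-\Big(1-\frac{|\kappa'|}z\Big)G+\frac mz=\Big(G-\frac12+\frac{|\kappa'|}{2z}\Big)^2-\frac{(z-\mu)(z-\mu+4\sqrt{n_1n_2})}{4z^2}.
\]
Also $|\Gamma_n'(q)|\le\sum_j|q+\eta_j|^{-2}\le|\Gamma_n(q)|/\Im q$. Put $P=\Gamma_n(q)^2-q$. For large $n$, the factor multiplying $F$ on the left of \eqref{eq:loop} is therefore $\varsigma^2\big(P+O((1+|\Gamma_n|)/\Im q)\big)$. With $F=\bar P|P|^2$, the right-hand side is at most $C\varsigma^2\,\E[|P|^2|\Gamma_n|^2]/(\Im q)^2$ in absolute value. H\"older's inequality gives $\|P\|_4\le C(1+\|\Gamma_n\|_4)/\Im q$, with $C$ independent of $q$.

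Since $|\Gamma_n|^2\le|P|+|q|$, we obtain $\|P\|_4\le C|q|^{1/2}/\Im q$. Since $\Im\Gamma_n\le0$, we have $|\Gamma_n-\sqrt q|\ge(|q|/2)^{1/2}$. Hence
\begin{equation}\label{eq:locallaw}
\limsup_{n\to\infty}\|\Gamma_n(q)+\sqrt q\|_4\le C/\Im q .
\end{equation}
So the Nevanlinna functions $-\Gamma_n$ are tight. Take a joint subsequential limit of the points and of $\Gamma_n$, and call the latter $\Gamma$. It satisfies \eqref{eq:locallaw}, so it has no linear term, and its poles are the points $-\mathfrak a_j$.

Let $N(x)=\#\{j:\mathfrak a_j\le x\}$. Let $1\le x\le x'\le2x$ and $\varepsilon=x^{-1/2}$. Sum the elementary estimate
\[
\mathbf 1_{u\ge0}=\frac12+\frac1\pi\arctan u+\frac u{\pi(1+u^2)}+O\Big(\frac1{1+u^2}\Big)
\]
over $j$, taking the difference between $u=(x'-\mathfrak a_j)/\varepsilon$ and $u=(x-\mathfrak a_j)/\varepsilon$. This gives Pleijel's formula
\[
N(x')-N(x)=-\frac1\pi\Im\int_x^{x'}\Gamma(-u+\ii\varepsilon)\,du+O\big(\varepsilon|\Gamma(-x+\ii\varepsilon)|+\varepsilon|\Gamma(-x'+\ii\varepsilon)|\big).
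\]
Deform the path into three sides of a rectangle of height $x$ and use \eqref{eq:locallaw}. The right-hand side becomes $\frac2{3\pi}(x'^{3/2}-x^{3/2})$, with an error $O(1+\log x)$ in $L^4$. Summing over dyadic intervals, we get
\[
\big\|N(x)-N(1)-\tfrac2{3\pi}x^{3/2}\big\|_4=O(\log^2x).
\]
Apply the Borel-Cantelli lemma on the grids $\delta\mathbb N$, with $\delta>0$ rational, and use that $N$ is monotone. We find $N(x)=\frac2{3\pi}x^{3/2}+o(\sqrt x)$ almost surely, which means that $\mathfrak a_j-\bar\eta_j\to0$.

Finally $\Gamma-\Gamma_{\mathfrak a}$ is a constant. It vanishes by \eqref{eq:Gammaasy} and \eqref{eq:locallaw} as $q\to\ii\infty$.
\end{proof}

\subsection{Tightness}

We write $\preceq$ for coordinatewise stochastic order. The function $\prod_{i<j}(\eta_j-\eta_i)_+^\beta$ is log-supermodular. The Holley-Preston inequality \cite{KR} therefore gives
\begin{equation}\label{eq:Holley}
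\PP[N,w]\preceq\PP[N,w']\qquad\text{if } w(x)w'(x')\ge w(x')w'(x)\text{ for all }x<x'.
\end{equation}

Fix an integer $d\ge1$ with $d\beta\ge|\alpha|$. Under $\PP[N,w]$, given the lowest $d$ points, the others have the law $\PP[N-d,w\psi]$, where $\psi(x)=\mathbf 1_{x>\eta_d}\prod_{i\le d}(x-\eta_i)^\beta$. If $\eta_1>0$, both functions $x^{\pm\alpha}\psi(x)$ are non-decreasing. Let $\eta^-$ have the law $\PP[m-d,w_0]$, and let $\eta^+$ have the law $\PP[m+d,w_0]$ conditioned on $\eta^+_1>0$. Then \eqref{eq:Holley} gives
\begin{equation}\label{eq:sandwich}
(\eta_j^-)_{j\le m-d}\preceq(\eta^{(n)}_{j+d})_{j\le m-d},\qquad (\eta^{(n)}_j)_{j\le m}\preceq(\eta^+_{j+d})_{j\le m}.
\end{equation}
The probability of the conditioning event stays bounded below. The sums in \eqref{eq:tails} are monotone in the points, and $\bar\eta_{j+d}-\bar\eta_j\to0$. So Lemma~\ref{lem:Lag} and \eqref{eq:sandwich} show that $\eta^{(n)}$ is tight and has regular tails. They also show that every subsequential limit $\eta$ satisfies $\eta_j-\bar\eta_j\to\sigma$ almost surely.

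\subsection{Subsequential limits are wall processes}

Take a convergent subsequence, and couple so that $(\eta^{(n)},\Gamma_n)\to(\eta,\Gamma_\eta)$ almost surely. Locally uniformly in $x$ we have
\[
(\log w_0)'(x)=\varsigma^{-1}(\theta-\alpha'/\Lambda)=\beta\ell_n+o(1).
\]
Hence, given the points with $j>K$, the first $K$ points have the one-body weight $x^\alpha e^{-U_n(x)}$ on $(0,\eta^{(n)}_{K+1})$, where $U_n(0)=0$ and
\[
U_n'(x)=\beta\Big(\sum_{j>K}\frac1{\eta^{(n)}_j-x}-\ell_n\Big)+o(1).
\]
On the event $\eta_{K+1}>0$, this tends to $\beta\Gamma_\eta^K(-x)$ locally uniformly on $[0,\eta_{K+1})$. It is bounded below, because the sum increases with $x$. By dominated convergence the conditional laws converge in total variation to \eqref{eq:Gibbs}. So $\eta$ has this conditional law on the event $\eta_{K+1}>0$. Letting $K\to\infty$ shows that $0<\eta_1<\eta_2<\cdots$ almost surely. Thus $\eta$ is an $(\alpha,\sigma)$-wall process.

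\subsection{Uniqueness}

Let $f$ be a bounded, increasing, Lipschitz function of finitely many coordinates. Such functions determine the law. Let $\eta$ and $\eta'$ be wall processes with the same $\alpha$ and with parameters $\sigma<\sigma'$. We claim that
\begin{equation}\label{eq:order}
\E f(\eta)\le\E f(\eta').
\end{equation}
Take them independent. The event that $\eta_j\le\eta_j'$ for all $j>K$ has probability tending to one as $K\to\infty$. On this event $\Gamma^K_\eta(-x)\ge\Gamma^K_{\eta'}(-x)$ for $0<x<\eta_{K+1}$. So the conditional laws \eqref{eq:Gibbs} are ordered by \eqref{eq:Holley}, and \eqref{eq:order} follows.

Write $\phi_n(\sigma_n)=\E f(\eta^{(n)})$, regarded as a function of $\sigma_n$. We next claim that
\begin{equation}\label{eq:equicont}
\phi_n(\sigma_n+\delta_n)-\phi_n(\sigma_n)\to0\qquad\text{whenever }\sigma_n\to\sigma,\quad0\le\delta_n\to0 .
\end{equation}
Translate the ensemble with parameter $\sigma_n+\delta_n$ by $-\delta_n$. On $\{\eta_1>0\}$, its density with respect to the ensemble with parameter $\sigma_n$ is proportional to $\prod_j(1+\delta_n/\eta_j)^\alpha$. This density can be written as
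\[
C_n\exp\Big(\alpha\int_0^{\delta_n}\Gamma_n(q)\,dq\Big).
\]
The two preceding subsections apply to both sequences of ensembles. Under both laws, therefore, $\eta_1$ stays above zero and away from it, and $\Gamma_n$ stays bounded on $[0,1]$, in probability. So the exponential tends to $1$ in probability under both laws. This forces $C_n\to1$, and the total variation distance tends to zero. This proves \eqref{eq:equicont}.

By \eqref{eq:order} we have $\limsup\phi_n(\sigma)\le\liminf\phi_n(\sigma+\delta)$ for every $\delta>0$. Together with \eqref{eq:equicont}, this shows that $\phi_n(\sigma_n)$ converges to a continuous function $\phi(\sigma)$. By \eqref{eq:order} again, every $(\alpha,\sigma)$-wall process satisfies $\phi(\sigma-\delta)\le\E f(\eta)\le\phi(\sigma+\delta)$. Uniqueness and convergence follow.

If $\alpha=0$, the limit is carried by the open set $\{\eta_1>0\}$. On this set its law is proportional to that of $(\sigma+\mathfrak a_j)$, by Lemma~\ref{lem:Lag}. This finishes the proof of Theorem~\ref{thm:wall}. \qed

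\part{Local statistics at two touching square roots}

\section{Proof of Theorem~\ref{thm:univ}(a)}\label{sec:a}

\subsection{Fields and test functionals}

In order to change scale later, we give a source a \emph{weight} $\hbar\in(0,1]$. The sources of Section~\ref{sec:results} have weight $1$. For a source of weight $\hbar$ the points are $x=x_0+\DBM_{\hbar T}(Ty)$, and we define
\[
\rho_{\dd}=\hbar\sum_j\delta_{y_j},\qquad Z_{\dd}(w)=x_0+Tw+\int\frac{\rho_{\dd}(dy)}{w-y},\qquad W(z)=\frac{z-x_0}T+\hbar\sum_i\frac1{x_i-z}.
\]
We call $W$ the \emph{field} of the source. Convergence of sources is defined as before.

For $R\ge1$ we have
\begin{equation}\label{eq:split}
Z_{\dd}(w)=e_0+e_1w+e_2w^2+\int_{|y|\le R}\frac{\rho_{\dd}(dy)}{w-y}+\int_{|y|>R}\frac{w^3\rho_{\dd}(dy)}{y^3(w-y)} .
\end{equation}
Here, with all integrals taken over $|y|>R$,
\[
e_0=x_0-\int\frac{\rho_{\dd}(dy)}y,\qquad e_1=T-\int\frac{\rho_{\dd}(dy)}{y^2},\qquad e_2=-\int\frac{\rho_{\dd}(dy)}{y^3}.
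\]
We also put $\varepsilon_R=\int_{|y|>R}y^{-4}\rho_{\dd}(dy)$. Entries with $|y_j|\le R$ are called \emph{near}, and the others \emph{far}.

If $\dd_n\to Z$ and $\rho(\{\pm R\})=0$, then $\varepsilon_R$ and the two integrals in \eqref{eq:split} converge. Hence $e_0,e_1,e_2$ converge too, and \eqref{eq:split} holds for $Z$. By Stieltjes inversion, $Z$ determines $\rho$ and all these limits.

Let $\NN$ be the space of holomorphic maps $\HH\to\HH\cup\R$ with locally uniform convergence. We extend these maps by $W(\bar z)=\overline{W(z)}$. They satisfy $|W'(z)|\le\Im W(z)/\Im z$. On compact subsets of $\HH$ they also satisfy $|W(z)|\le C|W(\ii)|$ and $\Im W(z)\asymp\Im W(\ii)$. The sets $\NN_M=\{|W(\ii)|\le M\}$ are compact. The measure in the Nevanlinna representation depends continuously on $W$, in the vague topology. So it suffices to prove that the fields converge in law.

A \emph{test functional} $F$ is a smooth real function of finitely many values $W^{(j)}(z_e)$, with $z_e\in\HH$, that vanishes when $|W(\ii)|\ge M$ for some $M$. These functionals are dense in $C_c(\NN)$. We write $\av F_{\dd}=\E F(W)$, and $DF$, $D^2F$ denote the derivatives of $F$. Constants may depend on $F$ and $\beta$, but \emph{not on the source or its weight}.

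\subsection{Adding one entry}

Let $\xi_0$ be a standard Gaussian variable, and let $\theta\xi_1,\theta\xi_2,\dots$ be Gamma variables of shape $\theta$. We take these independent of each other and of $x$. Put
\begin{equation}\label{eq:S}
S(z)=\frac{z-x_0}T-\sqrt{\frac\hbar{\theta T}}\,\xi_0+\hbar\sum_i\frac{\xi_i}{x_i-z}.
\end{equation}
The solutions $x'$ of $S(z)=y_*$ have the law of the points of $(x_0,T,(y,y_*))$. This is the recursive construction of the Gaussian $\beta$-ensemble with a source \cite{For}. Indeed, by \cite{FR} they interlace with $x$, and for $x_0=0$ their conditional density is a constant times
\[
\frac{\Delta(x')}{\Delta(x)^{\beta-1}}\prod_{i,j}|x_i'-x_j|^{\theta-1}\exp\Big(-\frac{\theta(|x'|^2-|x|^2)}{2\hbar T}+\frac{\theta y_*}\hbar\Big(\sum x_i'-\sum x_j\Big)\Big).
\]
Integrating against the law of $x$ and using the branching rule for $J$ \cite{GK} gives the assertion.

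The characteristic polynomial is multiplied by $T(S-y_*)$. So with $u=1/y_*$ the new field is
\begin{equation}\label{eq:step}
W^+=W+\hbar\frac{S'}{y_*-S}=W+\hbar\frac{uS'}{1-uS},\qquad |W^+(z)-W(z)|\le\frac\hbar{\Im z}.
\end{equation}
Given $x$, the joint cumulant of $S(z_1),\dots,S(z_j)$ is
\begin{equation}\label{eq:cum}
(j-1)!\,(\hbar/\theta)^{j-1}\,W[z_1,\dots,z_j],\qquad z_1,\dots,z_j\in\mathbb C\setminus\R,
\end{equation}
where the brackets denote a divided difference. In particular all moments of $S(\ii)$ are bounded when $W\in\NN_M$. Moreover $\Im S/\Im W$ is a convex combination of $1$ and $\xi_1,\xi_2,\dots$, so Jensen's inequality gives
\begin{equation}\label{eq:small}
\E\big[(\Im S(z)/\Im W(z))^{-\theta/2}\,\big|\,x\big]\le C .
\end{equation}

For $0<|u|\le1$ define $\dd\oplus u=(x_0+\hbar u,\,T+\hbar u^2,\,(y,1/u))$. If $1/u$ is far, this operation leaves $e_0$ and $e_1$ unchanged.

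\begin{lemma}\label{lem:three}
For every test functional $F$ there is a test functional $\mathcal AF$, depending polynomially on $\hbar$, such that
\[
\av F_{\dd\oplus u}=\av F_{\dd}+\hbar u^3\av{\mathcal AF}_{\dd}+O(\hbar u^4).
\]
\end{lemma}

\begin{proof}
For all $W,S\in\NN$ with $\Im S>0$ we have
\begin{equation}\label{eq:Taylor}
F\Big(W+\hbar\frac{uS'}{1-uS}\Big)=F(W)+\hbar\sum_{j=1}^3u^jQ_j+O\big(\hbar|uS(\ii)|^4\,\mathbf 1_{W\in\NN_{M+1}}\big).
\end{equation}
Here $Q_j$ is a homogeneous real polynomial of degree $j$ in finitely many values of $S$ and its derivatives. Its coefficients are test functionals of $W$ that are polynomial in $\hbar$. The first two are
\[
Q_1=DF[S'],\qquad Q_2=DF[SS']+\tfrac\hbar2D^2F[S',S'].
\]
To see \eqref{eq:Taylor}, note that every term vanishes if $W\notin\NN_{M+1}$, by the bound in \eqref{eq:step}. Let $W\in\NN_{M+1}$. If $|uS(\ii)|$ is below a small constant, then \eqref{eq:Taylor} is Taylor's formula. Otherwise the increment of $F$ is $O(\hbar)$ by \eqref{eq:step}, and the error term absorbs both this increment and the sum.

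By \eqref{eq:cum}, the conditional expectations $\mathcal L_jF=\E[Q_j\,|\,x]$ are test functionals, polynomial in $\hbar$. We have $\mathcal L_1F=DF[W']$, and therefore $\mathcal L_1^2F=DF[W'']+D^2F[W',W']$. Put $\mathcal G=\mathcal L_2-\frac\hbar2\mathcal L_1^2$ and $\phi_i(z)=(x_i-z)^{-2}$. Then
\begin{equation}\label{eq:G}
\mathcal GF=DF\Big[WW'+\frac\hbar2\Big(\frac1\theta-1\Big)W''\Big]+\frac{\hbar^3}{2\theta}\sum_iD^2F[\phi_i,\phi_i].
\end{equation}
We claim that
\begin{equation}\label{eq:flows}
\partial_{x_0}\av F=-\av{\mathcal L_1F},\qquad \partial_T\av F=-\av{\mathcal GF}.
\end{equation}
The first identity holds because $x_0$ only translates the field. For the second, let $\tilde x(t)=\DBM_{\hbar t}(y)$ and $m_t(\zeta)=\hbar\sum_i(\zeta-\tilde x_i(t))^{-1}$. It\^o's formula gives
\begin{equation}\label{eq:Ito}
dm_t=\Big(-m_tm_t'+\frac\hbar2\Big(\frac1\theta-1\Big)m_t''\Big)dt+\frac{\hbar^{3/2}}{\sqrt\theta}\sum_i\frac{dB_i}{(\zeta-\tilde x_i)^2}.
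\end{equation}
By Brownian scaling we may take $x=x_0+\tilde x(t)/t$ with $t=1/T$. Then
\begin{equation}\label{eq:Wm}
W(z)=\zeta-t\,m_t(\zeta),\qquad \zeta=t(z-x_0).
\end{equation}
Substituting \eqref{eq:Ito}, we find that at fixed $z$
\[
dW=\frac1{t^2}\Big(WW'+\frac\hbar2\Big(\frac1\theta-1\Big)W''\Big)dt-\frac{\hbar^{3/2}}{t\sqrt\theta}\sum_i\phi_i\,dB_i .
\]
By \eqref{eq:G} this gives $\partial_t\av F=t^{-2}\av{\mathcal GF}$, which proves \eqref{eq:flows}.

Iterating \eqref{eq:flows} shows that all derivatives of $\av F$ in $x_0$ and $T$ are expectations of test functionals, and hence bounded. Take expectations in \eqref{eq:Taylor} for the source $(x_0+\hbar u,T+\hbar u^2,y)$, and expand around $(x_0,T,y)$. The operator multiplying $u$ is $\hbar\mathcal L_1-\hbar\mathcal L_1=0$. The operator multiplying $u^2$ is
\[
\hbar\mathcal L_2-\hbar^2\mathcal L_1^2+\tfrac12\hbar^2\mathcal L_1^2-\hbar\mathcal G=0 .
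\]
The operator multiplying $u^3$ defines $\hbar\mathcal A$, and the remainder is $O(\hbar u^4)$.
\end{proof}

\subsection{Comparison of two sources}

\begin{proposition}\label{prop:compare}
Let $\dd$ and $\tilde\dd$ have the same weight and the same near entries, and let $T,\tilde T\ge2$. Then
\[
|\av F_{\dd}-\av F_{\tilde\dd}|\le C\Big(\sum_{j=0}^2|e_j-\tilde e_j|+\varepsilon_R+\tilde\varepsilon_R\Big),
\]
with $C$ independent of $R\ge1$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:three}, applied to $F$ and to $\mathcal AF$, gives for every source $\dd'$
\begin{equation}\label{eq:two}
\av F_{\dd'\oplus u'\oplus u''}=\av F_{\dd'}+\hbar(u'^3+u''^3)\av{\mathcal AF}_{\dd'}+O\big(\hbar(u'^4+u''^4)\big).
\end{equation}
We label far entries by their reciprocals, and we add or remove them only by means of $\oplus$. The \emph{cost} of an operation is the resulting change in $\av F$. By \eqref{eq:two} and Lemma~\ref{lem:three} we have three operations.
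\begin{itemize}
\item Adding or removing $u$ costs $O(\hbar|u|^3)$.
\item Adding the pair $u,-u$ costs $O(\hbar u^4)$.
\item Splitting $u$ into $u',u''$ of the same sign, with $u'^3+u''^3=u^3$, costs $O(\hbar u^4)$. This does not decrease $T$.
\end{itemize}

Fix the two sources and let $\delta\to0$. Split each far entry $u$ into $\pm N^{1/3}\delta$, with $N$ an integer, and a remainder of size less than $\delta$. Remove the remainders. This costs $o(1)$ and changes $T$ and $e_2$ by $o(1)$. In particular $T$ stays above $1$, so all our removals are legitimate.

Now split $N$ into $\lfloor N/2\rfloor$ and $\lceil N/2\rceil$, and repeat until all pieces equal $\pm\delta$. Each split multiplies the sum of the fourth powers of the pieces involved by at most $(2/3)^{1/3}$. So the total cost for the entry $u$ is $O(\hbar u^4)$. The total cost for both sources is $O(\varepsilon_R+\tilde\varepsilon_R)+o(1)$.

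The far entries are now $\pm\delta$, with multiplicities $N_\pm$ and $\tilde N_\pm$ of order at most $\delta^{-3}$. They satisfy $\hbar\delta^3(N_--N_+)=e_2+o(1)$, and likewise for $\tilde\dd$. In both sources raise the multiplicities to $\max(N_\pm,\tilde N_\pm)$, using pairs as far as possible. The pairs cost $o(1)$. The unpaired entries cost $O(|e_2-\tilde e_2|)+o(1)$.

The two sources now differ only in $x_0$ and $T$, by $e_0-\tilde e_0$ and $e_1-\tilde e_1$. The bounded derivatives \eqref{eq:flows} finish the proof.
\end{proof}

\subsection{Tightness}

\begin{lemma}\label{lem:LLN}
Let sources $\dd_j$ with weights $\hbar_j\to0$ converge to $\gamma w^2$, with $\gamma$ as in \eqref{eq:type}. Then for every $z\in\HH$ their fields satisfy $W(z)\to\omega:=(r_2+\ii r_1)\sqrt z$ in probability.
\end{lemma}

\begin{proof}
Note that $\omega\in\HH$ and $\gamma\omega^2=z$. For the function $\gamma w^2$, formula \eqref{eq:split} holds with
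\[
\rho(dy)=Ay^2\,dy,\quad A=-\Im\gamma/\pi>0,\qquad e_0=0,\quad e_1=2AR,\quad e_2=\Re\gamma,\quad\varepsilon_R=2A/R .
\]
Fix a large $R$. Let $\tilde\dd_j$ have the same weight, near entries, $e_0$ and $e_1$ as $\dd_j$. As its far entries take $\lfloor8R^3|\Re\gamma|/\hbar_j\rfloor$ copies of $-2R\sgn\Re\gamma$. Then $\tilde e_2\to\Re\gamma$ and $\tilde\varepsilon_R=O(1/R)$. Proposition~\ref{prop:compare} gives
\begin{equation}\label{eq:trunc}
\limsup_{j\to\infty}|\av F_{\dd_j}-\av F_{\tilde\dd_j}|\le C/R .
\end{equation}
By \eqref{eq:split}, the symbols of $\tilde\dd_j$ converge to a function that equals $\gamma w^2+O(|w|^3/R)$ for $|w|\le R/2$. By Rouch\'e's theorem, for large $j$ there are points $w_j=\omega+O(1/R)$ with $Z_{\tilde\dd_j}(w_j)=z$.

For $\tilde\dd_j$ the total mass of the measure is bounded, and $T$ is bounded above and below, as $j\to\infty$. So we can use characteristics in \eqref{eq:Ito}. Put $\zeta_t=w_j+t\,m_0(w_j)$ for $0\le t\le1/T$. Then $\zeta_{1/T}=(z-x_0)/T$ and $\Im\zeta_t\ge\Im z/T$. The difference $\delta_t=m_t(\zeta_t)-m_0(w_j)$ satisfies $\delta_0=0$ and
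\[
d\delta_t=-m_t'(\zeta_t)\,\delta_t\,dt+O(\hbar_j)\,dt+dM_t .
\]
Here $m_t'(\zeta_t)$ is bounded, and the martingale $M$ has quadratic variation $O(\hbar_j^2)$, with constants that depend on $R$. Gronwall's inequality gives $\delta_{1/T}\to0$ in probability. By \eqref{eq:Wm}, the field of $\tilde\dd_j$ at $z$ is $w_j-\delta_{1/T}/T$.

Choose $F$ so that on $\NN$ it is a bump function of $W(z)$, equal to $1$ near $\omega$. For all large $R$ we get $\av F_{\tilde\dd_j}\to1$. By \eqref{eq:trunc} we conclude that $\av F_{\dd_j}\to1$.
\end{proof}

Now let $\dd_n\to Z$ be as in Theorem~\ref{thm:univ}, with fields $W_n$. For $L\ge1$ consider the source $\dd_n^L=(x_0/L^2,T/L,y/L)$ of weight $L^{-3}$. Its symbol is $L^{-2}Z_{\dd_n}(Lw)$ and its field is $W_n(L^2z)/L$.

Put $\rho^L=L^{-3}\rho(L\,\cdot\,)$. The measures $(1+y^4)^{-1}\rho^L(dy)$ are bounded and tight, because $\rho([-R,R])=O(R^3)$. By \eqref{eq:type}, \eqref{eq:split} and Stieltjes inversion they converge to $(1+y^4)^{-1}Ay^2dy$. In particular $\int_{|y|>R}y^{-2}\rho(dy)=\infty$, so the parameter $T$ of $\dd_n$ tends to infinity.

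It also follows that $\dd_{n_j}^{L_j}\to\gamma w^2$ whenever $L_j\to\infty$ and $n_j$ grows fast enough. Lemma~\ref{lem:LLN} therefore gives, for $z\in\HH$ and $\delta>0$,
\begin{equation}\label{eq:tight}
\lim_{L\to\infty}\limsup_{n\to\infty}\PP\big(|W_n(L^2z)/L-(r_2+\ii r_1)\sqrt z|>\delta\big)=0 .
\end{equation}
By the Schwarz-Pick lemma, $W_n(\ii)$ is tight in the open half-plane $\HH$. So the fields are tight in $\NN$, and $\Im W_n(\ii)$ stays away from zero in probability.

\subsection{Conclusion}

Fix $R\ge1$ with $\rho(\{\pm R\})=0$. For large $n$ the near entries of $\dd_n$ are fixed in number, and they converge. We replace them by their limits, one at a time. By \eqref{eq:step}, changing $y_*$ to $y_*'$ changes the field by at most
\[
\frac{|y_*-y_*'|}{\Im z\;\Im S(z)},
\]
where $S$ belongs to the source without this entry. Those sources also converge to a function of tacnode type. By \eqref{eq:tight} and \eqref{eq:small}, $\Im S(\ii)$ stays away from zero in probability. So the replacements change $\av F$ by $o(1)$.

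If $\tilde\dd_n$ is a second sequence that converges to $Z$, Proposition~\ref{prop:compare} now gives
\[
\limsup_{n\to\infty}|\av F_{\dd_n}-\av F_{\tilde\dd_n}|\le C\int_{|y|>R}y^{-4}\rho(dy).
\]
The right-hand side tends to zero as $R\to\infty$. Together with tightness, this shows that $W_n$ converges in law to a field $W$ whose law depends only on $\beta$ and $Z$. The measure of $W$ is the point process $\mathcal P_\beta(Z)$.

By \eqref{eq:tight}, $W(L^2z)/L$ tends to $(r_2+\ii r_1)\sqrt z$ in probability in $\NN$. The measure of this function has density $r_1\sqrt x/\pi$ for $x>0$ and $r_2\sqrt{-x}/\pi$ for $x<0$. This gives the statement about the numbers of points. \qed

\section{Proof of Theorem~\ref{thm:univ}(b)}\label{sec:b}

Here $\hbar=1$. We order the entries so that $|y_1|\le|y_2|\le\cdots$, and we put $u_j=1/y_j$. For fixed $R$ we have
\begin{equation}\label{eq:u2}
\frac1T\sum_{|y_j|>R}u_j^2=1-\frac{e_1}T\to1 .
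\end{equation}
If $H$ is a GOE or GUE matrix, the eigenvalues of $x_0+T\diag(y)+\sqrt TH$ are the points of the source. We make the rows of $H$ Gaussian one at a time, in the order just chosen.

\subsection{Diagonal entries of the resolvent}

Let $H$ be any Wigner matrix. Put $G(z)=(x_0+T\diag(y)+\sqrt TH-z)^{-1}$ and $W=(z-x_0)/T+\Tr G$. A superscript $(j)$ refers to the minor without row and column $j$. Let $\mathbf v$ be the $j$th column of $H$ without $H_{jj}$. The Schur complement formula gives
\begin{equation}\label{eq:Schur}
G_{jj}=\frac1{T(y_j-S_j)},\quad W=W^{(j)}+\frac{S_j'}{y_j-S_j},\quad S_j:=\frac{z-x_0}T-\frac{H_{jj}}{\sqrt T}+\mathbf v^*G^{(j)}\mathbf v .
\end{equation}
We have $S_j\in\NN$, and the conditional mean of $S_j$ given the minor is $W^{(j)}$. At $z=\ii$ the squared Hilbert-Schmidt norm of $G^{(j)}$ is at most $\Im W^{(j)}$. By the moment inequality for quadratic forms \cite[Lemma~B.26]{BS}, all conditional moments of $S_j(\ii)$ are bounded when $W^{(j)}\in\NN_M$.

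Put $g_j=|G_{jj}(\ii)|$ and $d_j=\Im G_{jj}(\ii)$. Then
\[
d_j\le g_j\le\sqrt{d_j}\le1,\qquad \sum_jd_j\le\Im W(\ii).
\]
On compact sets of $z$ we have $|G_{jj}(z)|\le Cg_j$ and $|G_{jj}'(z)|\le Cd_j$. The $j$th rows and columns of $G(z)$ and $G'(z)$ have norm at most $C\sqrt{d_j}$.

\begin{lemma}\label{lem:deloc}
Let $\chi\ge0$ be a smooth, compactly supported function of $W(\ii)$. If $|y_j|>1$, then
\begin{equation}\label{eq:gd}
\E[\chi g_j^2]\le C(u_j^2T^{-2}+u_j^6),\qquad \E[\chi g_jd_j]\le C(|u_j|^3T^{-2}+u_j^6).
\end{equation}
Moreover $\E[\chi\sum_jg_j^2]\to0$ for sources that converge to a function of tacnode type.
\end{lemma}

\begin{proof}
All functions are evaluated at $\ii$. On the support of $\chi$ the value $W^{(j)}$ is bounded, since $|W-W^{(j)}|\le1$. The event that $W^{(j)}$ obeys this bound and $|u_jS_j|>1/2$ has probability $O(u_j^6)$, and on it we use $d_j\le g_j\le1$. If $|u_jS_j|\le1/2$, then \eqref{eq:Schur} gives $g_j\le2|u_j|/T$ and $d_j\le4u_j^2|S_j|/T$. This proves \eqref{eq:gd}.

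Next, we have $d_j=T^{-1}u_j^2\,\Im S_j\,|1-u_jS_j|^{-2}$. If $|u_jS_j|\le1/2$, then $W-W^{(j)}=O(|u_jS_j|)$. Keeping only this event, we get
\[
\E[\chi d_j]\ge\frac{u_j^2}T\Big(\E\big[\chi(W^{(j)})\,\Im W^{(j)}\big]-C|u_j|\Big)\ge\frac{u_j^2}T\Big(\E[\chi\,\Im W]-C'|u_j|\Big).
\]
Sum over the far indices, and use \eqref{eq:u2} and $\sum_jd_j\le\Im W$. This shows that the far indices carry nearly all of $\Im W$:
\[
\limsup_{n\to\infty}\E\Big[\chi\sum_{|y_j|\le R}d_j\Big]\le C/R .
\]
Use $g_j^2\le d_j$ for the near indices and \eqref{eq:gd} for the far ones, and let $R\to\infty$.
\end{proof}

\subsection{Replacing one row}

Let $F$ be a test functional that depends only on values $W(z_e)$. We assume that $F$ vanishes unless $L\,\Im W(\ii L)\ge2$, for some fixed $L$. It is enough to consider such functionals. Indeed, $L\,\Im W(\ii L)$ increases with $L$, and by \eqref{eq:tight} it tends to infinity for the limiting field.

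Suppose that the first $k-1$ rows and columns are already Gaussian, and that we now replace the $k$th. From here on $G$, $W$, $g_j$ and $d_j$ refer to the common minor. We condition on this minor and write $\E_k$ for the conditional expectation. By the bound in \eqref{eq:step}, only minors with $W\in\NN_{M+1}$ and $\Im W(\ii L)\ge1/L$ contribute.

Let $S$ and $\tilde S$ be the two versions of $S_k$. They differ only through $H_{kk}$ and the entries $v_j$ of $\mathbf v$ with $j>k$. The row defining $\tilde S$ is entirely Gaussian, so $\tilde S$ has the form \eqref{eq:S}.

Put $\mathbf S=(S(z_e),S'(z_e))_e$ and $\Theta_k=(\sum_{j>k}g_j^2)^{1/2}$. For a $C^3$ function $\psi$ with bounded third derivatives we claim that
\begin{equation}\label{eq:entry}
|\E_k\psi(\mathbf S)-\E_k\psi(\tilde{\mathbf S})|\le C\big(|D^2\psi(0)|+\|D^3\psi\|_\infty\big)(\Theta_k+T^{-1}).
\end{equation}
To prove this we exchange the entries one by one. As a function of $v_j$ we have $\mathbf S=\mathbf S_0+\lambda(v_j)+q|v_j|^2$. Here $\mathbf S_0$ has bounded moments and $|q|\le Cg_j$. The map $\lambda$ is real linear, and its coefficients have all $L^p$ norms $O(\sqrt{d_j})$.

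Expand $\psi$ to second order at $\mathbf S_0$. The terms of degree at most two in $v_j$ have the same expectation for both laws. The other terms and the remainder are
\[
O(d_j^{3/2}+g_j\sqrt{d_j}+g_j^2)=O(g_j\sqrt{d_j}).
\]
By the Cauchy-Schwarz inequality their sum over $j>k$ is $O(\Theta_k)$. The centered entry $H_{kk}$ contributes $O(1/T)$. This proves \eqref{eq:entry}.

\subsubsection*{Near rows}

Their number is bounded for fixed $R$. For each of them $\Theta_k\to0$ in probability on $\{W\in\NN_{M+1}\}$, by Lemma~\ref{lem:deloc}. Let $\psi_0$ be a smooth cutoff with compact support in the region where all $\Im S(z_e)>0$. By \eqref{eq:small} and the moment bounds, we can choose it so that $\E_k\psi_0(\tilde{\mathbf S})$ is as close to $1$ as we like, uniformly over the contributing minors. Apply \eqref{eq:entry} to $\psi_0$ and to $\psi_0\cdot F(W+S'/(y_k-S))$. We find that the replacement changes $\E F$ by $o(1)$.

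\subsubsection*{Far rows}

We use \eqref{eq:Taylor} with $u=u_k$. The expectations of $Q_1$ agree. Every monomial in $Q_2$ contains a derivative of $S$, and for non-real $z,z'$,
\[
\E_k[S(z)S'(z')]=W(z)W'(z')+\frac1\theta\Tr G(z)G'(z')+\sum_j\Big(\E|v_j|^4-1-\frac1\theta\Big)G_{jj}(z)G'_{jj}(z').
\]
This formula and its derivative in $z$ show that the expectations of $Q_2$ differ by $O(\sum_{j>k}g_jd_j)$. To the cubic polynomial $Q_3$ we apply \eqref{eq:entry}.

Take $R$ and $n$ so large that $\varepsilon_R\le1$ and $\sum_{|y_j|>R}u_j^2\le2T$. Our ordering then gives $\sum_{j>k}u_j^6\le u_k^2$, and also $\sum_{j>k}|u_j|^3\le2T/R$. By \eqref{eq:gd}, replacing row $k$ changes $\E F$ by at most a constant times
\[
u_k^2\Big(\frac1{RT}+u_k^2\Big)+|u_k|^3\big(T^{-1/2}+|u_k|\big)+u_k^4 .
\]
By the Cauchy-Schwarz inequality, the sum over the far rows is $O(R^{-1}+\sqrt{\varepsilon_R})$.

Letting $n\to\infty$ and then $R\to\infty$, we see that $\E F$ has the same limit as in the Gaussian case. \qed

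\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

By Corollary~\ref{cor:mixture} and Brownian scaling, given $\nu$ the positions \eqref{eq:X} are the points of the source $\dd_n$ with
\[
x_0=n^{1/6}(\sqrt{n_1}-\sqrt{n_2})=\frac{\kappa'}{(n^{-1/3}\mu)^{1/2}},\qquad T=n^{1/3},\qquad y=n^{-1/6}v^{-1/2}c(\nu).
\]
In the Wigner case they are the eigenvalues of $x_0+T\diag(y)+\sqrt TH$.

Put $\Omega_n=n^{-1/3}/\varsigma$, which tends to $\Omega$. The entries of $y$ are the numbers $\pm(h_n^2+\Omega_n\eta^{(n)}_j)^{1/2}$, together with $|\kappa|$ copies of $h_n\sgn\kappa$ and $|\kappa'|$ copies of $Y_n\sgn\kappa'$, where
\[
Y_n=\big(n^{-1/3}\mu+h_n^2+\Omega_n\sigma_n\big)^{1/2}\asymp n^{1/3}.
\]
Expand the contribution of the last group in powers of $w/Y_n$. Locally uniformly in $w$ we get
\begin{multline}\label{eq:Zn}
Z_{\dd_n}(w)=\Big(x_0-\frac{\kappa'}{Y_n}\Big)+\Big(T-\frac{2\ell_n}{\Omega_n}-\frac{|\kappa'|}{Y_n^2}\Big)w-\frac{\kappa'}{Y_n^3}w^2\\
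+\frac{|\kappa|}{w-h_n\sgn\kappa}-\frac{2w}{\Omega_n}\Gamma_n\Big(\frac{h_n^2-w^2}{\Omega_n}\Big)+O(n^{-1/3}).
\end{multline}
The coefficient of $w^2$ tends to
\[
\frac{p_2-p_1}{(\sqrt{p_1}+\sqrt{p_2})^3}=\frac{r_2^2-r_1^2}{(r_1^2+r_2^2)^2}=\Re\gamma .
\]
By \eqref{eq:etan}, the coefficient of $w$ equals $|\kappa'|(n^{1/3}\mu^{-1}-Y_n^{-2})=O(n^{-1/3})$. The constant term equals $\kappa'\big((n^{-1/3}\mu)^{-1/2}-Y_n^{-1}\big)$, and it tends to $-\frac12(h^2+\Omega\sigma)\Re\gamma$.

By Theorem~\ref{thm:wall} and Skorokhod's theorem, we may assume that $(\eta^{(n)},\Gamma_n)\to(\eta,\Gamma_\eta)$ almost surely. For $w\in\HH$ the argument of $\Gamma_n$ in \eqref{eq:Zn} avoids $(-\infty,0]$. Hence $Z_{\dd_n}\to Z_\eta$ locally uniformly on $\HH$.

The convergence of $\Im\Gamma_n(\ii)$ shows that the series $\sum_j(1+(\eta^{(n)}_j)^2)^{-1}$ have uniformly small tails. Also $|\kappa'|Y_n^{-4}\to0$. So the measures $(1+y^4)^{-1}\rho_{\dd_n}(dy)$ converge weakly, and $\dd_n\to Z_\eta$ in the sense of Definition~\ref{def:conv}.

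Since $\eta_j-\bar\eta_j$ is bounded, we have $\rho([-R,R])=O(R^3)$. For $w\in\HH$ we have $\sqrt{-w^2}=-\ii w$, so \eqref{eq:Gammaasy} gives
\[
\lim_{L\to\infty}L^{-2}Z_\eta(Lw)=\big(\Re\gamma-2\ii\,\Omega^{-3/2}\big)w^2=\frac{r_2^2-r_1^2-2\ii r_1r_2}{(r_1^2+r_2^2)^2}\,w^2=\gamma w^2 .
\]
Thus $Z_\eta$ is almost surely of tacnode type. By Theorem~\ref{thm:univ}, in both the bridge case and the Wigner case, the conditional law of the points given the source converges almost surely to the law of $\mathcal P_\beta(Z_\eta)$. Averaging over the source, by bounded convergence, proves Theorem~\ref{thm:main}. \qed

\end{document}
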